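\documentclass{amsart}

\usepackage[T1]{fontenc}
\usepackage{enumerate}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{claim}{Claim}
\newtheorem{pbm}{Problem}
\newtheorem{question}{Question}

\newcommand{\C}{\mathbb C}
\newcommand{\D}{\mathbb D}
\newcommand{\T}{\mathbb T}
\newcommand{\M}{\mathcal M}
\newcommand{\eps}{\varepsilon}
\renewcommand{\Re}{\operatorname{Re}}

\numberwithin{equation}{section}

\begin{document}

\title{Inverses, powers and invariant subspaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct an invertible mixing operator $T$ on $\ell^1$ which has no non-trivial closed invariant subspace, although $T^n$ has one for every integer $n\ne 1$. For Banach spaces, this gives a negative answer to the two problems of Halmos on the inverse and on the square of an operator. We also show that the non-constant affine maps are the only meromorphic functions which preserve the absence of invariant subspaces.
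\end{abstract}

\maketitle

\section{Introduction}

In this paper, $X$ is a separable infinite-dimensional complex Banach space, operators are bounded and linear, and invariant subspaces are closed. A vector $x$ is \emph{hypercyclic} for an operator $T$ if $\{T^nx:n\ge0\}$ is dense in $X$, and \emph{cyclic} if this set spans a dense subspace. Thus $T$ has no non-trivial invariant subspace exactly when all non-zero vectors are cyclic. The operator $T$ is \emph{mixing} if, given non-empty open sets $U$ and $V$, the set $T^n(U)$ meets $V$ for all large $n$. A mixing operator is \emph{hypercyclic}, that is, it has a hypercyclic vector. We refer to \cite{BM} for background.

One of the first things to ask about a dynamical property is whether it passes from $T$ to $T^{-1}$ and to the powers of $T$. Hypercyclicity does, by the theorems of Kitai~\cite{Kitai} and Ansari~\cite{Ansari}, and hence so does chaos. Frequent hypercyclicity passes to powers~\cite{BG}, but its behaviour under inversion was understood much later. Menet~\cite{Menet} separated chaos from frequent hypercyclicity with an operator on $\ell^1$ made of finite weighted shifts joined by small links. He then developed this construction to obtain an invertible frequently hypercyclic operator whose inverse is not frequently hypercyclic~\cite{MenetInv}.

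The oldest questions of this kind concern the property from which Linear Dynamics grew, namely that all non-zero vectors are cyclic. The first one is the third of the ten problems published by Halmos in 1970~\cite{Halmos}.

\begin{pbm}\label{pbinv}
If an invertible operator has a non-trivial invariant subspace, must its inverse have one?
\end{pbm}

The second one is also due to Halmos (see \cite{CG,FJKP}).

\begin{pbm}\label{pbsq}
If $T^2$ has a non-trivial invariant subspace, must $T$ have one? What if $T^2$ is replaced by $p(T)$, where $p$ is a polynomial of degree at least $2$?
\end{pbm}

Halmos asked these questions for Hilbert space. They became meaningful for Banach spaces when Enflo~\cite{Enflo} and Read~\cite{Read85} found operators without non-trivial invariant subspaces. In that setting, Cheng, Fang and Jiang~\cite{CFJ} answered Problem~\ref{pbinv} positively under spectral assumptions (see also \cite{JJW}), and Problem~\ref{pbsq} was studied by Contino and Gallardo-Guti\'errez~\cite{CG} (see also the survey \cite{CP}).

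The examples for which the matter has been examined behave well. Read's operator whose non-zero vectors are all hypercyclic~\cite{Read88} shares this property with its positive powers, by Ansari's theorem. Gallardo-Guti\'errez and Read~\cite{GGR} built a quasinilpotent operator $T$ on $\ell^1$ such that $f(T)$ has no non-trivial invariant subspace for any non-constant analytic germ $f$. An operator without non-trivial invariant subspaces on Hilbert space was announced very recently, and there are now quasinilpotent examples on Hilbert space and on reflexive $L^p$-spaces (see \cite{QN,Lp}). Translates of quasinilpotent operators cannot decide Problem~\ref{pbinv}: by Runge's theorem, $T$ and $T^{-1}$ have the same invariant subspaces unless $\sigma(T)$ separates $0$ from $\infty$. We know of no earlier counterexample to either problem on a complex Banach space.

We solve both problems for Banach spaces with a single operator. Our results hold on $\ell^1$, on $L^1[0,1]$ and, more generally, whenever $X$ contains a complemented copy of $\ell^1$. They do not cover Hilbert space.

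\begin{theorem}\label{main}
Suppose that $X$ contains a complemented copy of $\ell^1$. There exists an invertible mixing operator $T$ on $X$ which has no non-trivial invariant subspace and such that $T^n$ has a non-trivial invariant subspace for every integer $n\ne1$.
\end{theorem}

The operators $T$ and $a_1T+a_0$ have the same invariant subspaces when $a_1\neq0$. The next theorem shows that this trivial case is the only one in which nothing can go wrong.

\begin{theorem}\label{mero}
Suppose that $X$ contains a complemented copy of $\ell^1$, and let $f$ be a meromorphic function on $\C$ which is not a polynomial of degree at most $1$. There exists an operator $T$ on $X$, whose spectrum contains no pole of $f$, such that $f(T)$ has a non-trivial invariant subspace and $T$ has none.
\end{theorem}

Both results come from one construction, in which the mechanism that destroys invariant subspaces is confined to a single boundary point of the spectrum. Invariant subspaces reappear as soon as a function $f$ hides this point. Let $\D$ be the open unit disc and $\T$ the unit circle. Given a set $W\subset\C$, we write $\widehat W$ for the union of the open discs whose boundary is contained in $W$. We also write $W_\kappa=\{z:\operatorname{dist}(z,W)\le\kappa\}$.

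\begin{theorem}\label{general}
Suppose that $X$ contains a complemented copy of $\ell^1$. Let $0<\kappa\le1$ and let $\Omega$ be a bounded connected open set such that
\[\D\subset\Omega\subset\{z\in\C:\Re z>-1\}.\]
There exists an operator $T$ on $X$ with $\sigma(T)\subset\Omega_\kappa$ such that
\begin{enumerate}[\rm(i)]
\item $T$ has no non-trivial invariant subspace;
\item $f(T)$ has a non-trivial invariant subspace whenever $f$ is holomorphic near $\Omega_\kappa$ and $f(\T)\subset\widehat{f(\Omega)}$;
\item $\chi(T)$ is mixing whenever $\chi$ is an affine map with $|\chi(1/2)|<1<|\chi(0)|$.
\end{enumerate}
\end{theorem}

\section{Proof of Theorems~\ref{main} and~\ref{mero}}

We take Theorem~\ref{general} for granted in this section. Observe that $W\subset\widehat W$ when $W$ is open.

\begin{proof}[Proof of Theorem~\ref{main}]
Let $S$ be the operator given by Theorem~\ref{general} for $\kappa=1/2$ and
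\[\Omega=\{z\in\C:\Re z>-1\ \text{and}\ 1<|z-3|<5\}.\]
Put $T=\frac4{11}(S-3I)$. This operator is invertible because $3\notin\Omega_\kappa$. It has no non-trivial invariant subspace by (i), and it is mixing by (iii).

The case $n=0$ is obvious, so let $n\ne0,1$ and $f(z)=(z-3)^n$. The set $f(\Omega)$ is open and $\T\setminus\{-1\}\subset\Omega$. By (ii), it is therefore enough to check that $f(-1)\in\widehat{f(\Omega)}$. If $|n|\ge2$, take $\omega\ne1$ with $\omega^n=1$. Then $3-4\omega\in\Omega$ and $f(-1)=f(3-4\omega)\in f(\Omega)$. If $n=-1$, then $f(-1)=-1/4$ lies inside the circle $\{|w|=1/2\}$, which is the image of $\{|z-3|=2\}\subset\Omega$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{mero}]
If $f$ has a pole $a'$, let $a$ be any point which is not a pole. Otherwise $f$ is entire and not injective, and we take $a\ne a'$ with $f(a)=f(a')$. Let $H$ be an open half-plane with $a\in\partial H$ and $a'\in H$, and let $H_0$ be the connected open set obtained by removing the poles of $f$ from $H$.

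In the first case $f(H_0)$ contains all points of large modulus, and in the second it is a neighbourhood of $f(a)$. In both cases, $f(H_0)$ contains a circle $C$ which surrounds $f(a)$. Since $f$ is open, $C\subset f(H_1)$ for some compact set $H_1\subset H_0$.

Let $D\subset H$ be an open disc tangent to $\partial H$ at $a$, so small that $\overline D$ contains no pole and $f(\overline D)$ lies inside $C$. Choose a connected open set $H_2$, relatively compact in $H_0$, which contains $H_1$ and the centre of $D$. Let $\chi$ be the complex affine map with $\chi(\D)=D$ and $\chi(-1)=a$.

Theorem~\ref{general} applies to $\Omega=\chi^{-1}(H_2\cup D)$, and $f\circ\chi$ satisfies the assumptions of (ii) if $\kappa$ is small enough. If $S$ is the resulting operator, then $T=\chi(S)$ is as required.
\end{proof}

\section{Proof of Theorem~\ref{general}}

\subsection{Construction of the operator $T$}

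Like the operators in \cite{Menet} and \cite{Read85}, our operator is a small perturbation of a direct sum of finite shifts. Two kinds of blocks are modelled on Read's construction. In the terminology of \cite{GR}, our \emph{copies} play the role of the (a)-fan and our \emph{amplifiers} that of the (b)-fan. There are two main differences. Our shifts are translated, so that the spectrum can have holes. Moreover, the effect of an amplifier is read on the resolvent near the point $-1$, and not on the powers of $T$.

We may assume that $X=Y\oplus_1\ell^1$, where $Y$ is separable and possibly zero. Let $(e_j)_{j\ge0}$ be the canonical basis of $\ell^1$ and $(e_j^*)$ the coordinate functionals. We set
\[M=2+\sup_{z\in\Omega}|z|\quad\text{and}\quad\gamma_n=1+\kappa2^{-n-1}\quad(n\ge0),\]
and we let $\alpha_n<\beta_n$ be the two points which cut $[\gamma_{n+1},\gamma_n]$ into three equal parts.

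We define subspaces $F_n$ and finite rank operators $A_n$ on $F_n$, starting from $F_0=Y$ and $A_0=0$. \emph{Step $n$} is determined by a length $L\ge1$, a centre $d\in\C$, a weight $\rho\ge0$, a vector $w_n\in F_{n-1}$ and a functional $\varphi_n\in F_{n-1}^*$. Let $h_1^n,\dots,h_L^n$ be the first $L$ vectors $e_j$ which are not in $F_{n-1}$; we often drop the superscript. Let $E_n$ be their span, put $F_n=F_{n-1}\oplus E_n$ and define
\[
\left\{\begin{array}{ll}
A_nx=A_{n-1}x+\varphi_n(x)h_1&\quad\text{if }x\in F_{n-1},\\
A_nh_i=dh_i+\rho h_{i+1}&\quad\text{if }1\le i<L,\\
A_nh_L=dh_L+w_n.&
\end{array}\right.
\]
We denote by $B_n$ the operator on $E_n$ given by the last two formulas without the term $w_n$, and we put $B_0=A_0$. The \emph{disc} of the step is $\{|z-d|\le\rho\}$. A Neumann series gives
\begin{equation}\label{line}
\|(\zeta-B_n)^{-1}\|\le(|\zeta-d|-\rho)^{-1}\quad\text{if }|\zeta-d|>\rho.
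\end{equation}
Let $P_n$ be the canonical projection of $X$ onto $F_n$. A functional on $F_n$ is always extended to $X$ by composition with $P_n$. For $x\in X$, we write $x^n_i$ for the coordinate of $x$ on $h^n_i$.

Step $n$ is \emph{ordinary} if $d\in\Omega$, its disc is contained in $\overline\Omega$, and $w_n=0$ or $\varphi_n=0$. In this case $A_n$ is block triangular, so that $\sigma(A_n)\subset\sigma(A_{n-1})\cup\{d\}$. All steps will be ordinary except the amplifiers, and we will always have $\sigma(A_n)\subset\Omega$.

The size of the links is governed by positive numbers $\theta_n$ with $\theta_0=\kappa/8$ and $\theta_n\le\theta_{n-1}/2$. The number $\theta_n$ is fixed between steps $n$ and $n+1$, subject to finitely many upper bounds which are known at that moment. The copies will satisfy $\varphi_n=0$. Every other step will satisfy
\begin{equation}\label{small}
\|w_n\|\le\theta_{n-1}/2\quad\text{and}\quad\|\varphi_n\|\le\theta_{n-1}/2.
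\end{equation}

Our first tool is a matrix form of Runge's method of moving poles.

\begin{claim}\label{push}
Suppose that $s$ steps have been made and that $\sigma(A_s)\subset\Omega$. Let $d\in\Omega$ and $\eps>0$.
\begin{enumerate}[\rm(a)]
\item Given $v\in F_s$, we can make ordinary steps $s+1,\dots,s'$ satisfying \eqref{small} and find $g\in F_{s'}$ and $N\ge1$ with $\|g-v\|\le\eps$ and $(A_{s'}-d)^Ng=0$.
\item Given $\varphi\in F_s^*$, we can make ordinary steps $s+1,\dots,s'$ satisfying \eqref{small} and find $c\in F_{s'}^*$ and $N\ge1$ with $\|c-\varphi\|\le\eps$ and $c(A_{s'}-d)^N=0$.
\end{enumerate}
\end{claim}

\begin{proof}
(a) Since $A_s$ has finite rank, $v$ is a finite sum of generalized eigenvectors. We only use steps with $\varphi_n=0$, and such steps preserve generalized eigenvectors. We may therefore assume that $v$ is killed by a power of $A_s-\lambda$, where $\lambda\in\Omega$.

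As $\Omega$ is connected, $\lambda$ can be joined to $d$ by a finite chain of points, each at distance less than some $\rho$ from the next, such that the closed discs of radius $\rho$ around them lie in $\Omega$. It is thus enough to treat the case where $\lambda$ and $d$ are consecutive points of this chain. We make a step with centre $d$, weight $\rho$, length $L$ and
\[w_{s+1}=\eps^{-1}\rho^{1-L}(A_s-d)^Lv.\]
This vector tends to $0$ as $L\to\infty$ because $|\lambda-d|<\rho$, so \eqref{small} holds for large $L$. Since $(A_{s+1}-d)^Lh_1=\rho^{L-1}w_{s+1}$, the vector $g=v-\eps h_1$ is killed by $(A_{s+1}-d)^L$.

(b) The argument is the transpose of the previous one and uses steps with $w_n=0$. If $\varphi$ is killed by a power of $A_s-\lambda$, we take $\varphi_{s+1}=\eps^{-1}\rho^{1-L}\varphi(A_s-d)^L$. We have $h_L^*(A_{s+1}-d)^L=\rho^{L-1}\varphi_{s+1}$, so $c=\varphi-\eps h_L^*$ satisfies $c(A_{s+1}-d)^L=0$.
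\end{proof}

The next claim describes the amplifiers. Part (a) will destroy the invariant subspaces of $T$, and part (b) will produce those of $f(T)$.

\begin{claim}\label{ampli}
Suppose that $n-1$ steps have been made and that $A=A_{n-1}$ satisfies $\sigma(A)\subset\Omega$. Let $b\in F_{n-1}$, $c\in F_{n-1}^*$, and let $q$ be a non-zero polynomial whose zeros lie in $\D$. Assume that
\[q(A)b=0,\qquad c\,q(A)=0\qquad\text{and}\qquad c(A^ib)=0\quad\text{for all }i\ge0.\]
Fix $\eta,\delta,K>0$ and make step $n$ with centre $0$, weight $\gamma_n$, $w_n=\eta b$ and $\varphi_n=\eta c$. Then $\sigma(A_n)\subset\Omega$, and the following holds if the length $L$ is large enough.
\begin{enumerate}[\rm(a)]
\item Let $x\in F_n$ and $y\in F_n^*$ with $\|x\|\le K$ and $\|y\|\le1$. If
\[|y((\zeta-A_n)^{-1}x)|\le K\quad\text{for all }\zeta\in[-\beta_n,-\alpha_n],\]
then $|c(P_{n-1}x)\,y(b)|\le\delta$.
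\item For all $x\in F_{n-1}$ and $y\in F_{n-1}^*$ of norm at most $1$, there is a complex measure $\mu$ on $\gamma_{n-1}\T$ with $\|\mu\|\le2^{-n}$ such that
\[y(\psi(A_n)x)=y(\psi(A_{n-1})x)+\int\psi\,d\mu\]
for every function $\psi$ holomorphic near $\Omega_\kappa$.
\end{enumerate}
\end{claim}

\begin{proof}
Let $\zeta\notin\sigma(A)\cup\{0\}$, and write $R(\zeta)=(\zeta-A)^{-1}$, $P=P_{n-1}$ and $t=\zeta/\gamma_n$. As $R(\zeta)$ is a polynomial in $A$, we have $c(R(\zeta)b)=0$. Using this, we find that the equation $(\zeta-A_n)x'=x$ has the unique solution
\begin{equation}\label{res}
x'=R(\zeta)Px+\eta\,h_L^*(v)R(\zeta)b+v,
\end{equation}
where
\[v=(\zeta-B_n)^{-1}\xi\quad\text{and}\quad\xi=(x-Px)+\eta\,c(R(\zeta)Px)h_1.\]
Hence $\sigma(A_n)\subset\sigma(A)\cup\{0\}\subset\Omega$. We record that
\[(\zeta-B_n)^{-1}h_i=\zeta^{-1}\sum_{j=i}^Lt^{i-j}h_j.\]
Moreover, if $q_\zeta(z)=(q(\zeta)-q(z))/(\zeta-z)$, then
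\begin{equation}\label{poles}
q(\zeta)\,cR(\zeta)=c\,q_\zeta(A)\quad\text{and}\quad q(\zeta)R(\zeta)b=q_\zeta(A)b.
\end{equation}
So $cR(\zeta)$ and $R(\zeta)b$ are rational functions of $\zeta$ whose poles lie in $\D$.

(a) Consider the functions
\[U(\zeta)=\eta\,c(R(\zeta)Px)+\sum_{i=1}^Lx^n_it^{i-1},\qquad
V(\zeta)=\eta\,y(R(\zeta)b)+\sum_{j=1}^Ly(h_j)t^{L-j}.\]
Put $\xi_i=h_i^*(\xi)$, $y_j=y(h_j)$ for $j<L$, and $y_L=y(h_L)+\eta\,y(R(\zeta)b)$. By \eqref{res},
\begin{align*}
y((\zeta-A_n)^{-1}x)&=y(R(\zeta)Px)+\frac1\zeta\sum_{i\le j}\xi_iy_jt^{i-j}\\
&=y(R(\zeta)Px)+\frac{t^{1-L}}{\zeta}U(\zeta)V(\zeta)-\frac1\zeta\sum_{i>j}x_i^n\,y(h_j)\,t^{i-j}.
\end{align*}
On $J=[-\beta_n,-\alpha_n]$, we have $|t|\le\beta_n/\gamma_n<1$. The first and last terms of the last line are therefore bounded on $J$ independently of $L$, $x$ and $y$. Under the assumption of (a), we get
\begin{equation}\label{product}
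\sup_J|UV|\le C(\beta_n/\gamma_n)^{L-1},
\end{equation}
where $C$ does not depend on $L$, $x$ or $y$.

By \eqref{poles}, the functions $qU$ and $qV$ are holomorphic and locally bounded in $\gamma_n\D$, again uniformly in $L$, $x$ and $y$. Since $\zeta R(\zeta)\to I$ at infinity, the residue theorem gives
\[\frac1{2\pi i}\int_\T U(\zeta)\,d\zeta=\eta\,c(Px)\quad\text{and}\quad\frac1{2\pi i}\int_\T V(\zeta)\,d\zeta=\eta\,y(b).\]
Suppose that (a) fails for arbitrarily large $L$. By Montel's theorem, we may assume that the corresponding functions $qU$ and $qV$ converge locally uniformly in $\gamma_n\D$. The product of the two integrals above has modulus at least $\eta^2\delta$, so neither limit is identically zero. However, the product of the limits vanishes on $J$ by \eqref{product}. This contradicts the identity theorem.

(b) For $x\in F_{n-1}$ and $y\in F_{n-1}^*$, formula \eqref{res} gives
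\[y((\zeta-A_n)^{-1}x)-y(R(\zeta)x)=\frac{\eta^2}{\zeta}\Big(\frac{\gamma_n}\zeta\Big)^{L-1}c(R(\zeta)x)\,y(R(\zeta)b)=:\Psi(\zeta).\]
The poles of the rational function $\Psi$ lie in $\D$, and $\gamma_{n-1}\overline\D\subset\Omega_\kappa$. Thus the required identity holds with $d\mu=\frac1{2\pi i}\Psi(\zeta)\,d\zeta$ on $\gamma_{n-1}\T$. Since $\gamma_n<\gamma_{n-1}$, the norm of $\mu$ tends to $0$ as $L\to\infty$, uniformly in $x$ and $y$.
\end{proof}

We now list the steps. We fix
\begin{itemize}
\item a sequence $(\lambda_r)_{r\ge1}$ which is dense in $\Omega$ and takes each of its values infinitely often;
\item vectors $v_k\in Y\oplus\operatorname{span}\{e_j:j<k\}$ and numbers $d_k\in\{0,1/2\}$, for $k\ge1$, such that $\{v_k:k\ge k_0,\ d_k=d\}$ is dense in $X$ for every $k_0$ and every $d\in\{0,1/2\}$;
\item a sequence $(y_i^*)_{i\ge1}$ in the unit ball of $Y^*$ which separates the points of $Y$.
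\end{itemize}
We also put $\eps_k=2^{-k}$ and $p_k(z)=2(z-d_k)$. The steps are grouped into rounds, and \emph{round $r$} has three parts.

\begin{enumerate}[(R1)]
\item We make a step of length $1$, centre $\lambda_r$ and weight $0$, with $w_n=0$ and $\varphi_n=0$. The new basis vector is denoted by $\hat e_r$.
\item We apply Claim~\ref{push}(a) to $v_r$. This brings us to a step $n_r\ge r$ and gives $g_r\in F_{n_r}$ and $L_r\ge1$ such that
\[\|g_r-v_r\|\le\eps_r\quad\text{and}\quad p_r(A_{n_r})^{L_r}g_r=0.\]
We set
\[C_r=2L_r(2M)^{L_r}\eps_r^{-1}(1+\|g_r\|)\quad\text{and}\quad\Gamma_r=\max_{k\le r}C_k,\]
and we require that
\begin{equation}\label{level}
C_r\theta_{n_r}\le\theta_{n_r-1}.
\end{equation}
For $n\ge n_r$ and $1\le i\le L_r+1$, we will write
\[u^n_{r,i}=\eps_r^{-1}p_r(A_n)^{i-1}g_r.\]
\item We go through \emph{phases} $k=r,r-1,\dots,1$, in this order. Phase $k$ consists of one \emph{test of level $k$} for each of the functionals $y_1^*,\dots,y_r^*$, and one for each $e_j^*$ such that $e_j$ has been used before the phase starts.
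\end{enumerate}

It remains to describe a test of level $k$ for a functional $\varphi$ in round $r$. Let $s$ be the number of steps made before the test, so that $\varphi\in F_s^*$. The \emph{accuracy} of the test is $\tau=2^{-s}/\Gamma_r$, and we require that
\begin{equation}\label{accuracy}
\theta_s\le\tau/(6\Gamma_r^2).
\end{equation}

\begin{enumerate}[(T1)]
\item We apply Claim~\ref{push}(b). This brings us to a step which we denote by $n-2\ge s$, and gives $c_0\in F_{n-2}^*$ and $N\ge1$ such that
\[\|c_0-\varphi\|\le\tau/(3\Gamma_r^2)\quad\text{and}\quad c_0A_{n-2}^N=0.\]
\item Step $n-1$ is a \emph{copy of level $k$}. It has length $L_k$, centre $d_k$, weight $1/2$, and
\[\varphi_{n-1}=0,\qquad w_{n-1}=\tfrac12u^{n-2}_{k,L_k+1}.\]
Let $\pi:F_{n-1}\to F_{n-2}$ be the projection with $\pi h_i^{n-1}=u^{n-2}_{k,i}$, and put
\[b_{n-1}=g_k-\eps_kh_1^{n-1}\quad\text{and}\quad c=c_0\pi.\]
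The operator $p_k(A_{n-1})$ sends $h_i^{n-1}$ to $h^{n-1}_{i+1}$ for $i<L_k$, and it sends $h^{n-1}_{L_k}$ to $u^{n-2}_{k,L_k+1}$. It follows that
\begin{equation}\label{copy}
\pi A_{n-1}=A_{n-2}\pi,\qquad\pi b_{n-1}=0,\qquad p_k(A_{n-1})^{L_k}b_{n-1}=0.
\end{equation}
\item Step $n$ is an \emph{amplifier}. By \eqref{copy}, we have $cA_{n-1}^N=0$ and $c(A_{n-1}^ib_{n-1})=0$ for all $i$. So we can make the step given by Claim~\ref{ampli} for $b=b_{n-1}$, $c$ and $q(z)=z^Np_k(z)^{L_k}$. We take $\eta$ small enough for \eqref{small} to hold, and
\[\delta=\frac{\eps_k\tau}3,\qquad K=K_n:=1+\frac{1+\Gamma_r}{\alpha_n-\gamma_{n+1}}.\]
Once the length has been chosen, we require that
\begin{equation}\label{after}
(1+\Gamma_r)\theta_n\le\frac1{2\Lambda_n^2},\quad\text{where}\quad\Lambda_n=K_n+\Gamma_r\sup_{\zeta\le-\alpha_n}\|(\zeta-A_n)^{-1}\|.
\end{equation}
\end{enumerate}

Each round is finite, each level has infinitely many copies, and $\bigcup_nF_n$ is dense in $X$. Denoting by $h^n_{\mathrm{last}}$ the last vector of step $n$, we finally define
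\begin{equation}\label{defT}
Tx=\Big(\bigoplus_{n\ge0}B_n\Big)x+\sum_{n\ge1}(h^n_{\mathrm{last}})^*(x)\,w_n+\sum_{n\ge1}\varphi_n(x)\,h_1^n.
\end{equation}
The operator $A_m$ is given by the same formula restricted to $n\le m$. We write $A_\infty=T$, so that $u^\infty_{k,i}=\eps_k^{-1}p_k(T)^{i-1}g_k$.

\begin{claim}\label{basic}
The operator $T$ is bounded and has the following properties.
\begin{enumerate}[\rm(a)]
\item If $n<m\le\infty$, then $\|A_m\|\le M-1$ and $\|(A_m-A_n)|_{F_n}\|\le\theta_n$.
\item If $n_k\le n\le m\le\infty$, then $\|u^m_{k,i}\|\le C_k$ and $\|u^m_{k,i}-u^n_{k,i}\|\le C_k\theta_n$.
\item If step $m$ is a copy of level $k$, then $\|w_m\|\le\theta_{n_k-1}$.
\item We have $\sigma(T)\subset\Omega_\kappa$. If $\psi$ is holomorphic near $\Omega_\kappa$, then $\psi(A_n)x\to\psi(T)x$ for every $x\in\bigcup_mF_m$.
\end{enumerate}
\end{claim}

\begin{proof}
By \eqref{small}, we have $\sum_{m>n}\|\varphi_m\|\le\theta_n$, which gives the second inequality of (a). Since we work in an $\ell^1$-sum, the first series in \eqref{defT} defines an operator of norm $\sup_n\|w_n\|$.

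Assume that $\|w_l\|\le\theta_0$ for all $l\le m$. Then
\begin{equation}\label{pert}
\Big\|A_l-\bigoplus_{j\le l}B_j\Big\|\le2\theta_0=\kappa/4\qquad(l\le m).
\end{equation}
All the discs lie in $\Omega_{\kappa/2}$, so $\|A_l\|\le M-1$ and $\|p_k(A_l)\|\le2M$ for $l\le m$. The inequalities of (b) follow from this and from the identity
\[p_k(A_m)^jg_k-p_k(A_n)^jg_k=2\sum_{l=0}^{j-1}p_k(A_m)^{j-1-l}(A_m-A_n)p_k(A_n)^lg_k.\]
If step $m+1$ is a copy of level $k$, then (b), \eqref{level} and $u^{n_k}_{k,L_k+1}=0$ give $\|w_{m+1}\|\le C_k\theta_{n_k}\le\theta_{n_k-1}$. Otherwise $w_{m+1}$ satisfies \eqref{small}. By induction, $\|w_l\|\le\theta_0$ for all $l$. Thus $T$ is bounded, and the same estimates hold for $m=\infty$. This proves (a), (b) and (c).

Let $\zeta\notin\Omega_\kappa$. By \eqref{line} and \eqref{pert}, $\zeta-A_m$ is invertible and $\|(\zeta-A_m)^{-1}\|\le4/\kappa$ for every $m\le\infty$. Hence, by (a),
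\[\|(\zeta-T)^{-1}x-(\zeta-A_n)^{-1}x\|\le(4/\kappa)^2\theta_n\|x\|\qquad(x\in F_n),\]
and (d) follows from the Cauchy formula.
\end{proof}

\subsection{$T$ has no non-trivial invariant subspace}\label{trans}

We call $(x,y)\in X\times X^*$ an \emph{orthogonal pair} if $\|x\|\le1$, $\|y\|\le1$ and $y(T^ix)=0$ for all $i\ge0$.

Let step $n$ be an amplifier of round $r$. The links created after step $n$ are negligible for this amplifier, except for the vectors $w_m$ of the copies of level at most $r$. To take these into account, we introduce the projection $Q_n:X\to F_n$ defined, for $m>n$, by
\[Q_nh^m_i=\left\{\begin{array}{cl}u^n_{k,i}&\quad\text{if step $m$ is a copy of level $k\le r$},\\ 0&\quad\text{otherwise}.\end{array}\right.\]
By Claim~\ref{basic}(b), we have $\|Q_n\|\le\Gamma_r\le K_n$.

\begin{claim}\label{model}
If $(x,y)$ is an orthogonal pair, then
\[|y((\zeta-A_n)^{-1}Q_nx)|\le K_n\quad\text{for all }\zeta\le-\alpha_n.\]
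\end{claim}

\begin{proof}
Let $T_n$ be the operator obtained from \eqref{defT} by the following changes for all $m>n$. We replace $\varphi_m$ by $0$. We replace $w_m$ by $\frac12u^n_{k,L_k+1}$ if step $m$ is a copy of level $k\le r$, and by $0$ otherwise.

Each $w_m$ has moved by at most $\Gamma_r\theta_n$. This follows from Claim~\ref{basic}(b) for the copies of level at most $r$, from Claim~\ref{basic}(c) for the other copies (since $n_k-1\ge n$ when $k>r$), and from \eqref{small} for the remaining steps. Therefore
\begin{equation}\label{close}
\|T-T_n\|\le(1+\Gamma_r)\theta_n.
\end{equation}

Let $B=\bigoplus_{m>n}B_m$. As in \eqref{copy}, we have $Q_nT_n=A_nQ_n$, and clearly $(I-P_n)T_n=B(I-P_n)$. The isomorphism $x\mapsto(Q_nx,(I-P_n)x)$ thus conjugates $T_n$ to $A_n\oplus B$, which yields
\[(\zeta-T_n)^{-1}=(\zeta-A_n)^{-1}Q_n+(I-Q_n)(\zeta-B)^{-1}(I-P_n).\]
The discs of all steps after $n$ lie in $\{\Re z\ge-\gamma_{n+1}\}$. By \eqref{line}, the last term has norm at most $K_n-1$ for $\zeta\le-\alpha_n$. In particular, $\|(\zeta-T_n)^{-1}\|\le\Lambda_n$ for these $\zeta$.

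By \eqref{after} and \eqref{close}, the half-line $(-\infty,-\alpha_n]$ lies in the resolvent set of $T$, and $\|(\zeta-T)^{-1}-(\zeta-T_n)^{-1}\|\le1$ on it. The function $y((\zeta-T)^{-1}x)$ vanishes for large $|\zeta|$, so it vanishes on this half-line by analytic continuation. The claim follows.
\end{proof}

We write $k(m)$ for the level of the copy $m$.

\begin{claim}\label{test}
Consider a test of level $k$ for $\varphi$ in round $r$, with accuracy $\tau$ and amplifier $n$. If $(x,y)$ is an orthogonal pair with $|y(g_k)|\ge2\eps_k$, then
\[|\varphi(x)|\le\tau+\sum_m\sum_{i=1}^{L_{k(m)}}|x^m_i|\,|\varphi(u^\infty_{k(m),i})|,\]
where $m$ runs over the copies with $m\ge n-1$ and $k(m)\le r$.
\end{claim}

\begin{proof}
We keep the notation of (T1)--(T3) and set $z=\pi P_{n-1}Q_nx$, so that $\|z\|\le\Gamma_r^2$. We have $|y(b_{n-1})|\ge\eps_k$. Claims~\ref{model} and~\ref{ampli}(a) then give
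\[|c_0(z)|=|c(P_{n-1}Q_nx)|\le\delta/\eps_k=\tau/3,\]
and hence $|\varphi(z)|\le2\tau/3$.

By definition of $\pi$ and $Q_n$,
\[z=P_{n-2}x+\sum_m\sum_ix^m_i\,z^m_i,\]
where $m$ runs over the same copies as in the statement, $z^{n-1}_i=u^{n-2}_{k,i}$, and $z^m_i=\pi P_{n-1}u^n_{k(m),i}$ for $m>n$. The operator $\pi P_{n-1}$ has norm at most $\Gamma_r$ and fixes $u^{n-2}_{k(m),i}$. So Claim~\ref{basic}(b) and \eqref{accuracy} give
\[\|z^m_i-u^\infty_{k(m),i}\|\le2\Gamma_r^2\theta_{n-2}\le\tau/3.\]
Since $\varphi(P_{n-2}x)=\varphi(x)$ and $\|x\|\le1$, the result follows.
\end{proof}

\begin{claim}\label{noinv}
$T$ has no non-trivial invariant subspace.
\end{claim}

\begin{proof}
Let $\M\ne X$ be an invariant subspace, and let $y$ be a functional of norm $1$ which vanishes on $\M$. The sequence $(g_k)$ is dense in $X$, so we can fix $k_0$ with $|y(g_{k_0})|\ge2\eps_{k_0}$. Let $x\in\M$ with $\|x\|\le1$. Then $(x,y)$ is an orthogonal pair, and Claim~\ref{test} applies to all tests of level $k_0$. We show that $x=0$.

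We first prove that $x$ is very small on the copies of level greater than $k_0$. For $r\ge k_0$, let $S_r$ be the set of those $j$ such that $e_j$ belongs to a copy of level greater than $k_0$ made in round $r$, and let
\[\omega_r=\sum_{j\in S_r}|e_j^*(x)|.\]
Because of the order of the phases, each $e_j^*$ with $j\in S_r$ is tested in phase $k_0$ of round $r$. Distinct tests of this round start from distinct values $s\ge r$, so their accuracies add up to at most $2^{1-r}/\Gamma_r$. Next, $e_j\notin F_{n_r}$ for $j\in S_r$. For every $k\le r$ and every $i$, it follows that
\[\sum_{j\in S_r}|e_j^*(u^\infty_{k,i})|\le\|u^\infty_{k,i}-u^{n_r}_{k,i}\|\le\Gamma_r\theta_{n_r}\le\frac{2^{-r}}{\Gamma_r}.\]
The last inequality comes from \eqref{accuracy} for the first test of the round. We now apply Claim~\ref{test} to each $e_j^*$ with $j\in S_r$, extend the sum there to all copies of level at most $r$, and add up over $j$. We obtain
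\begin{equation}\label{fine}
\omega_r\le3\cdot2^{-r}/\Gamma_r.
\end{equation}

Now let $\varphi$ be one of the functionals $y_i^*$ or $e_j^*$. For all large $r$, it is tested in phase $k_0$ of round $r$. We split the sum in Claim~\ref{test} according to whether $k(m)\le k_0$ or $k_0<k(m)\le r$. By Claim~\ref{basic}(b), we get
\[|\varphi(x)|\le2^{-r}+\Gamma_{k_0}\|x-P_{n_r}x\|+\Gamma_r\sum_{r'\ge r}\omega_{r'}.\]
Since $(\Gamma_r)$ is non-decreasing, \eqref{fine} shows that the last term is at most $6\cdot2^{-r}$. Letting $r\to\infty$, we find that $\varphi(x)=0$. These functionals separate the points of $X$, so $x=0$.
\end{proof}

\subsection{$f(T)$ has a non-trivial invariant subspace}

Let $y\in X^*$ be the functional which vanishes on $Y$, is equal to $1$ at every vector $\hat e_r$, and vanishes at the other vectors $e_j$. It has norm $1$. Seen through $y$, each $\hat e_r$ is almost an eigenvector of $T$.

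\begin{claim}\label{almost}
For every $r\ge1$, there is a complex measure $\mu_r$ on $\{1\le|z|\le\gamma_r\}$ with $\|\mu_r\|\le2^{-r}$ such that
\[y(\psi(T)\hat e_r)=\psi(\lambda_r)+\int\psi\,d\mu_r\]
for every function $\psi$ holomorphic near $\Omega_\kappa$.
\end{claim}

\begin{proof}
Let $m\ge r$ be the step which creates $\hat e_r$, and put $a_n=y(\psi(A_n)\hat e_r)$ for $n\ge m$. Then $a_m=\psi(\lambda_r)$, and $a_n\to y(\psi(T)\hat e_r)$ by Claim~\ref{basic}(d).

Let $n>m$. If step $n$ is of type (R1), then $F_{n-1}$ is invariant under $A_n$ and $a_n=a_{n-1}$. In all other cases, $y$ vanishes on $E_n$. If the step is ordinary, then $A_n$ is block triangular and again $a_n=a_{n-1}$. If it is an amplifier, then $a_n-a_{n-1}$ is given by the measure of Claim~\ref{ampli}(b). We let $\mu_r$ be the sum of these measures.
\end{proof}

We will absorb these errors by means of the representation theorem of Brown, Shields and Zeller~\cite{BSZ} for dominating sequences, whose short proof we recall. The use of such sequences to build invariant subspaces goes back to S.~Brown~\cite{Brown}.

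\begin{claim}\label{dom}
Let $W\subset\C$ be a bounded open set and let $(z_r)_{r\ge r_0}$ be a dense sequence in $W$. For every complex measure $\nu$ carried by $\widehat W$, there is a sequence $(a_r)_{r\ge r_0}$ with $\sum_r|a_r|\le2\|\nu\|$ such that
\[\int G\,d\nu=\sum_{r\ge r_0}a_rG(z_r)\quad\text{for every polynomial }G.\]
\end{claim}

\begin{proof}
The set $\widehat W$ is a countable union of open discs with boundary in $W$. After splitting $\nu$, we may assume that it is carried by one of them, and that this disc is $\D$. The set $Z=\{r\ge r_0:z_r\in\D\}$ indexes a sequence which is dense in an annulus $\{\rho<|z|<1\}$. Hence $\sup_{r\in Z}|G(z_r)|=\|G\|_\infty$ for all $G\in H^\infty(\D)$.

By the Poisson formula, a measure on $\D$ defines an element of the predual $L^1/H^1_0$ of $H^\infty(\D)$, whose norm is at most the norm of the measure. The operator $a\mapsto\sum_ra_r\delta_{z_r}$ from $\ell^1(Z)$ to this predual has an isometric adjoint. It therefore maps the open unit ball onto the open unit ball, which proves the claim.
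\end{proof}

\begin{claim}
If $f$ is holomorphic near $\Omega_\kappa$ and $f(\T)\subset\widehat{f(\Omega)}$, then $f(T)$ has a non-trivial invariant subspace.
\end{claim}

\begin{proof}
The assumption implies that $f$ is not constant on $\Omega$, so $W=f(\Omega)$ is a bounded open set. Since $\widehat W$ is open, there is $r_0\ge2$ such that $f$ maps $\{1\le|z|\le\gamma_{r_0}\}$ into $\widehat W$. The points $z_r=f(\lambda_r)$, $r\ge r_0$, are dense in $W$.

Let $\mathcal L$ be the $\ell^1$-space indexed by $\{r\ge r_0\}$, with canonical basis $(\mathbf 1_r)$. For $r\ge r_0$, Claim~\ref{dom} applied to the image of $\mu_r$ under $f$ gives $a^r\in\mathcal L$ with $\|a^r\|\le2^{1-r}$ and
\[\int G\circ f\,d\mu_r=\sum_{j\ge r_0}a^r_jG(z_j)\quad\text{for every polynomial }G.\]
The operator $N$ on $\mathcal L$ defined by $N\mathbf 1_r=a^r$ has norm at most $1/2$, so $I+N$ is invertible. For $a\in\mathcal L$ and $x=\sum_ra_r\hat e_r$, Claim~\ref{almost} gives
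\[y(G(f(T))x)=\sum_{j\ge r_0}((I+N)a)_j\,G(z_j).\]

Choose distinct $r,r'\ge r_0$ with $\lambda_r=\lambda_{r'}$, and take $a=(I+N)^{-1}(\mathbf 1_r-\mathbf 1_{r'})$. Then $x\ne0$ and $y(G(f(T))x)=0$ for every polynomial $G$. The closed span of the orbit of $x$ under $f(T)$ is thus a non-zero invariant subspace contained in $\ker y$.
\end{proof}

\subsection{$\chi(T)$ is mixing}

The following is a variant of the argument of Godefroy and Shapiro~\cite{GS}, with the vectors $b_m$ of (T2) in place of eigenvectors.

\begin{claim}
If $\chi$ is affine and $|\chi(1/2)|<1<|\chi(0)|$, then $\chi(T)$ is mixing.
\end{claim}

\begin{proof}
Let $U$ and $V$ be non-empty open sets. Choose $k$ and $k'$ with $d_k=1/2$ and $d_{k'}=0$ such that $U$ contains the ball of radius $2\eps_k$ around $g_k$ and $V$ contains the ball of radius $2\eps_{k'}$ around $g_{k'}$. Let $m$ and $m'$ be copies of levels $k$ and $k'$. Then $\|b_m-g_k\|=\eps_k$ and $\|b_{m'}-g_{k'}\|=\eps_{k'}$. By \eqref{copy},
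\[(A_m-\tfrac12)^{L_k}b_m=0\quad\text{and}\quad A_{m'}^{L_{k'}}b_{m'}=0.\]
The exponents do not depend on $m$ and $m'$, and the operators $A_n$ are uniformly bounded. By the binomial formula, $\chi(A_m)^jb_m\to0$ as $j\to\infty$, uniformly in $m$. In the same way, the vectors
\[z_{m',j}=\sum_{i<L_{k'}}\binom{-j}{i}\chi(0)^{-j-i}\,(\chi(A_{m'})-\chi(0))^i\,b_{m'}\]
satisfy $\chi(A_{m'})^jz_{m',j}=b_{m'}$ and tend to $0$ as $j\to\infty$, uniformly in $m'$.

Hence, for all large $j$ and all $m$ and $m'$, we have $\|z_{m',j}\|<\eps_k$ and $\|\chi(A_m)^jb_m\|<\eps_{k'}/2$. Fix such a $j$. By Claim~\ref{basic}(a), the norm of $\chi(T)^j-\chi(A_n)^j$ on $F_n$ tends to $0$ as $n\to\infty$. Taking $m$ and $m'$ large enough, we get $b_m+z_{m',j}\in U$ and $\chi(T)^j(b_m+z_{m',j})\in V$.
\end{proof}

This completes the proof of Theorem~\ref{general}.

\section{Conclusion and remarks}

The table below shows which of the properties mentioned in the introduction pass to the inverse (when it exists) and to the positive powers of a Banach space operator.

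\begin{center}
\medskip
\begin{tabular}{l|l|l}
Property & Inverse & Powers\\ \hline
hypercyclic & yes \cite{Kitai} & yes \cite{Ansari}\\
chaotic & yes & yes\\
frequently hypercyclic & no \cite{MenetInv} & yes \cite{BG}\\
all non-zero vectors cyclic & no (Theorem~\ref{main}) & no (Theorem~\ref{main})
\end{tabular}
\medskip
\end{center}

If $T$ is the operator of Theorem~\ref{main}, then $T^{-1}$ is mixing and has non-trivial invariant subspaces, none of which is invariant under $T$. We also note that, for $\Omega=\D$, the arguments up to the end of Section~\ref{trans} form a short proof of Read's theorem on $\ell^1$.

Our proof needs a non-reflexive space. When $m$ runs over the copies of a fixed level $k$, the vectors $b_m$ stay within $\eps_k$ of $g_k$ and $p_k(T)^{L_k}b_m\to0$. In a reflexive space, a weak cluster point of these vectors would be a generalized eigenvector of $T$, and it would be non-zero as soon as $\|g_k\|>\eps_k$. We therefore leave open the original form of Problem~\ref{pbinv}.

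\begin{question}
Is there an invertible operator $T$ on Hilbert space such that $T^{-1}$ has a non-trivial invariant subspace and $T$ has none?
\end{question}

If all non-zero vectors are hypercyclic for $T$, then Ansari's theorem prevents the positive powers of $T$ from having non-trivial invariant subspaces. It says nothing about the inverse.

\begin{question}
Is there an invertible operator whose non-zero vectors are all hypercyclic and whose inverse has a non-trivial invariant subspace?
\end{question}

\end{document}
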